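\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbf}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Nm}{Nm}
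\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Symmetric Spaces, Hall Modules, and the Satake Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Satake isomorphism for every symmetric space $X$ of an unramified reductive $p$-adic group. It identifies the spherical Hecke module of $X$ with a module of Weyl group invariants, and sends each orbit of the maximal compact subgroup to a symmetrization of Hall-Littlewood type. It also gives the Plancherel formula, and shows that the Hecke module is Cohen-Macaulay. The group need not be split, and nothing is assumed about $p$, the reduction of $X$, or the types of its roots.

For symmetric matrices we find the Weyl group action in closed form. This describes the Hall module of abelian $p$-groups with symmetric pairings for all $p$, including $p=2$, and proves the dyadic analogue of Hironaka's freeness conjecture.
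\end{abstract}

\maketitle

\section{Introduction}

The spherical Hecke algebra of a $p$-adic general linear group acts on functions of invertible matrices, of alternating matrices, and of unramified Hermitian matrices. These three actions are described by Hall-Littlewood polynomials, with parameters $t=q^{-1}$ \cite{Mac2}, $t=q^{-2}$ \cite{HS} and $t=-q^{-1}$ \cite{Hi2}. Shen and Van Peski \cite{SVP} turned the last two into a theory of Hall modules for abelian $p$-groups with pairings. They asked what happens for symmetric pairings, and named two obstacles: the isomorphism classes are not indexed by partitions, and the known results on spherical functions are not explicit enough. Both are most serious when $p=2$, where a symmetric matrix need not even be diagonalizable over the integers.

All four spaces of matrices are symmetric spaces. Our main result, Theorem \ref{thm:main}, is a single theorem of this kind for all symmetric spaces of unramified groups. Its proof uses no classification, either of the spaces or of the orbits on them, and this is why it holds for every $p$. In Theorem \ref{thm:sym} we apply it to symmetric pairings.

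\subsection{The Satake transform of a symmetric space}\label{subsec:setting}
Fix a finite extension $F$ of $\Q_p$, with ring of integers $\mf o$, uniformizer $\pi$ and residue field $\mathbb F_q$. We write algebraic groups and varieties in bold and their $F$-points in ordinary type. A subscript $0$ on a group denotes its $\mf o$-points. Let
\begin{itemize}
\item[] $\mb G$ be a connected reductive group over $\mf o$, and $K=G_0$;
\item[] $\cH$ be the convolution algebra of compactly supported $K$-biinvariant functions $G\to\C$;
\item[] $\mb B=\mb T\mb U$ be a Borel subgroup over $\mf o$, and $I\subset K$ the preimage of $\mb B(\mathbb F_q)$;
\item[] $\theta$ be an involution of $\mb G_F$, which need not preserve $K$;
\item[] $\mb X=\mb G_F/\mb H$, where $\mb H$ is an open $F$-subgroup of the fixed group of $\theta$;
\item[] $M(X)$ be the $\cH$-module of compactly supported $K$-invariant functions on $X=\mb X(F)$.
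\end{itemize}

We need some standard structure, recalled fully in Section \ref{sec:prelim}. The open $\mb B$-orbit in $\mb X$ has the form $\mb X^\circ\cong\mb N\times\mb T_X$, where $\mb N$ is the unipotent radical of a parabolic subgroup $\mb P=\mb L\mb N$ and $\mb T_X$ is a quotient torus of $\mb T$. Put $Y=T_0\backslash T_X$, and let $y(x)\in Y$ be the image of $x\in X^\circ$. The group $T$ acts on $Y$ through a lattice $\La$, which acts freely with a finite number $d$ of orbits. So the space $\C[Y]$ with basis $([y])_{y\in Y}$ is free of rank $d$ over the Laurent polynomial ring $R=\C[\La]$. If $\cK$ is the fraction field of $R$, then
\[
\C(Y):=\cK\otimes_R\C[Y]
\]
is the space of $\C^d$-valued rational functions on the torus $Z=\Hom(\La,\C^\times)$. The little Weyl group $W_X$ acts on $Z$. Let $Z^1$ be the maximal compact subgroup of $Z$, and let $Z^+\supset Z^1$ be the set of $z$ for which $\log|z|$ lies in the closed dominant chamber. The classical Satake transform $h\mapsto\hat h$ makes $R$ an $\cH$-algebra, see \eqref{eq:res}.

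The \emph{Satake transform} of $f\in M(X)$ is the formal series
\begin{equation}\label{eq:S}
\cS f=c^{-1}\,\cR f,\qquad \cR f=\sum_{y\in Y}\Big(\delta(y)^{-1/2}\int_N f(ny)\,dn\Big)[y].
\end{equation}
Here $\delta$ is the modulus character of $P$, and $c\in\cK$ is the explicit product \eqref{eq:c} over the roots of $\mb N$. Call $x\in X$ \emph{reduced} if $Ix\subset X^\circ$. To a reduced point we attach the finite sum
\begin{equation}\label{eq:phi}
\phi_x=\int_I\delta(y(bx))^{1/2}\,[y(bx)]\,db\ \in\ \C[Y],
\end{equation}
where $db$ has total mass $1$. It plays the part of the monomial $x_1^{\la_1}\cdots x_n^{\la_n}$ in the definition of a Hall-Littlewood polynomial. We give $X$ the invariant measure \eqref{eq:measure}, and $Z^1$ its Haar probability measure.

\begin{theorem}\label{thm:main}
For every symmetric space $X$ as above, the following hold.
\begin{enumerate}
\item (Weyl group action) Each $\cS f$ lies in $\C(Y)$, and $\cS(h*f)=\hat h\,\cS f$ for $h\in\cH$. There is a unique action $w\mapsto S_w$ of $W_X$ on $\C(Y)$ which fixes every $\cS f$ and satisfies $S_w(r\phi)=w(r)S_w\phi$ for $r\in\cK$.
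\item (Satake isomorphism) The transform is a bijection
\[
\cS:M(X)\longrightarrow\{\phi\in\C(Y):\ \phi\text{ is $W_X$-invariant and has no pole on }Z^+\}.
\]
\item (Macdonald formula) Every $K$-orbit in $X$ contains a reduced point, and for any reduced $x$,
\begin{equation}\label{eq:macdonald}
\cS 1_{Kx}=\vol(Kx)\sum_{w\in W_X}S_w\phi_x,\qquad
\frac1{\vol(Kx)}=\sum_{w\in W_X}\int_{Z^1}\langle S_w\phi_x,\phi_x\rangle_{\C^d}\,dz.
\end{equation}
\item (Plancherel formula) The $S_w$ are unitary operators on $L^2(Z^1,\C^d)$, and $|W_X|^{-1/2}\cS$ extends to a unitary isomorphism $L^2(X)^K\to L^2(Z^1,\C^d)^{W_X}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:CM}
The action of $\cH$ on $M(X)$ extends to $R^{W_X}$, and over this ring $M(X)$ is isomorphic to a direct summand of $R^d$. In particular, $M(X)$ is a finitely generated Cohen-Macaulay $\cH$-module whose dimension is the rank of $\La$. If $R^{W_X}$ is regular, then $M(X)$ is projective of rank $d$ over it.
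\end{corollary}

The operator attached to a simple reflection depends only on a symmetric space of rank one (Proposition \ref{prop:rankone}). We compute it in closed form for symmetric matrices, and do not tabulate the other spaces of rank one.

\begin{rmk}
For alternating or unramified Hermitian matrices, $\C[Y]=\C[x_1^{\pm1},\ldots,x_n^{\pm1}]$. The formulas of \cite{HS,Hi2} say that $S_w=\kappa^{-1}\circ w\circ\kappa$, where $\kappa=\prod_{i<j}\frac{x_i-tx_j}{x_i-x_j}$ and $t=q^{-2}$ or $-q^{-1}$. After multiplication by $\kappa$, the target in (2) becomes the ring of symmetric Laurent polynomials, and \eqref{eq:macdonald} becomes a multiple of $P_\la(x_1,\ldots,x_n;t)$.
\end{rmk}

Theorems of this kind were first proved one family at a time, for example in \cite{Mac1,HS,Hi2,Off,HK}. The closest general result is due to Sakellaridis \cite{Sak}, who treats the wider class of spherical varieties. He assumes that $\mb G$ is split and imposes axioms of good reduction. His Satake isomorphism and Plancherel formula need further hypotheses, which exclude roots of type $N$ and hence symmetric matrices. In another direction, \cite{SV,Del} decompose all of $L^2(X)$, and Delorme, Harinck and Sakellaridis \cite{DHS} prove a Paley-Wiener theorem for all of $C_c^\infty(X)$. Those theorems are stated in terms of the discrete and cuspidal spectra of all the boundary degenerations of $X$, and in \cite{DHS} of a fractional ideal, none of which are determined there. Theorem \ref{thm:main} has no such terms: the $K$-invariant functions see only the most degenerate boundary, and the only condition on their poles is to avoid $Z^+$.

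To prove Theorem \ref{thm:main} we realize $\cS$ as the adjoint of a map $\cE:\C[Y]\to M(X)$, and show that $\cS\cE=\sum_wS_w$. This framework comes from \cite{Cas,SV,DHS}, and we give direct proofs of the parts we use. Two further arguments make it yield the theorem. First, a deformation theorem of Knop and R\"ohrle \cite{KR} produces a reduced point in every orbit, so $\cE$ is surjective. Second, a volume estimate on $H$ keeps the poles out of $Z^+$. Since $Z^+$ meets every $W_X$-orbit, a partition of unity then identifies the image of $\cS$ and splits $\cE$.

\begin{rmk}
The hypothesis on $\mb G$ cannot be dropped. Let $E/F$ be a ramified quadratic extension, and consider $\mathrm{SL}_2(E)/\mathrm{SL}_2(F)$. The vertices of the tree of $F$ lie at even distances in the tree of $E$. Assign $\pm1$ to their two classes, and $0$ to all other even vertices. This function is $\mathrm{SL}_2(F)$-invariant, is supported on two orbits, and sums to zero around every odd vertex. So it spans a one-dimensional Hecke submodule, and Corollary \ref{cor:CM} fails.
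\end{rmk}

\subsection{Groups with symmetric pairings}
Let $X_n$ be the space of invertible symmetric $n\times n$ matrices over $F$, with $\GL_n(F)$ acting by $x\mapsto gxg^t$. A point of $X_n^\circ$ is a matrix $x=u\,\mathrm{diag}(a_1,\ldots,a_n)\,u^t$ with $u$ upper unitriangular. Here
\[
y(x)=a\in Y=(F^\times/\mf o^{\times2})^n,\qquad \delta(a)=\prod_i|a_i|^{(n+1-2i)/2},
\]
and $W_X$ is the symmetric group, generated by the transpositions $s_i=(i,i+1)$. We view $\C(Y)$ as the rational functions of a character $\omega=(\omega_1,\ldots,\omega_n)$ of $Y$, by setting $[a](\omega)=\prod_i\omega_i(a_i)$. Then $R=\C[z_1^{\pm1},\ldots,z_n^{\pm1}]$ with $z_i=\omega_i(\pi)^2$.

Let $\psi$ be an additive character of $F$ with conductor $\mf o$. For $\Delta\in F^\times$, let $E=F[\epsilon]/(\epsilon^2+\Delta)$. For a character $\eta$ of $F^\times/\mf o^{\times2}$, put
\begin{equation}\label{eq:Gamma}
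\Gamma_\Delta(\eta)=-\frac{\eta(2\pi)^2}{\gamma(\frac12,\ \eta\circ\Nm_{E/F},\ \psi\circ\Tr_{E/F})},
\end{equation}
where $\gamma$ is Tate's local factor \cite{Tate}.

Let $\mathsf A,\mathsf B$ be finite $\mf o$-modules with perfect symmetric pairings into $F/\mf o$, and let $\mu$ be a partition. Following \cite{SVP}, let $G^{\mathsf A}_{\mu,\mathsf B}$ count the submodules $A'\subset\mathsf A$ of cotype $\mu$ such that $A'^\perp\subset A'$ and $A'/A'^\perp\cong\mathsf B$. These are the structure constants of the \emph{symmetric Hall module}. For integral $x\in X_n$, give $\cok(x)=\mf o^n/x\mf o^n$ the pairing $u^tx^{-1}v$. Define
\[
P_{\mathsf A}=\sum_x\vol(Kx)\sum_{w\in W_X}S_w\phi_x,
\]
where $x$ runs over reduced representatives of the finitely many $K$-orbits of integral matrices with $\cok(x)\cong\mathsf A$.

\begin{theorem}\label{thm:sym}
For every $p$ and every $n$, the following hold.
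\begin{enumerate}
\item The Weyl group action for $X_n$ is given by
\[
(S_{s_i}[a])(\omega)=\Gamma_{a_ia_{i+1}}(\omega_{i+1}/\omega_i)\cdot[s_ia](\omega).
\]
\item $M(X_n)$ is a free $\cH$-module of rank $[F^\times:F^{\times2}]^n$. For $F=\Q_2$ this rank is $8^n$.
\item The $P_{\mathsf A}$ for which $\mathsf A$ can be generated by $n$ elements are linearly independent, the others vanish, and for $\mu$ of length at most $n$,
\[
q^{\sum_i(n+1-2i)\mu_i/2}\,P_\mu(z_1,\ldots,z_n;q^{-1})\,P_{\mathsf B}=\sum_{\mathsf A}G^{\mathsf A}_{\mu,\mathsf B}\,P_{\mathsf A}.
\]
\end{enumerate}
\end{theorem}

For odd $p$, functional equations on $X_n$ go back to Hironaka \cite{Hi1}, who conjectured (2) in that case. Corato-Zanarella \cite{CZ} proved her conjecture by counting lattices, and raised the problem of finding a Satake isomorphism for $X_n$. Theorems \ref{thm:main} and \ref{thm:sym} together give one.

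\subsection{Plan of paper}
Section \ref{sec:prelim} collects known results. In Section \ref{sec:E} we construct reduced points and the map $\cE$, and in Section \ref{sec:W} the operators $S_w$. Section \ref{sec:poles} locates the poles and proves Theorem \ref{thm:main} and Corollary \ref{cor:CM}. Theorem \ref{thm:sym} is proved in Section \ref{sec:sym}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symmetric spaces}
The variety $\mb X$ is affine. A point $x=g\mb H$ has a stabilizer $\mb H_x$ and an involution $\theta_x=\mathrm{Int}(g)\,\theta\,\mathrm{Int}(g)^{-1}$, both defined over $F$ when $x\in X$. A torus is \emph{$\theta$-split} if $\theta$ acts on it by inversion. We use the following facts from \cite{Vust,HW}.

\begin{proposition}\label{prop:structure}
\begin{enumerate}
\item $B$ has finitely many orbits on $X$, and each contains a point $x$ with $\theta_x\mb T=\mb T$. We take such a point $x_0\in X^\circ$ as the base point, so that $\theta=\theta_{x_0}$.
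\item The roots fixed by $\theta$ are those of the Levi factor $\mb L\supset\mb T$ of a parabolic subgroup $\mb P=\mb L\mb N\supset\mb B$. The involution $\theta$ is trivial on the derived group of $\mb L$, and takes $\mb P$ to its opposite $\bar{\mb P}=\mb L\bar{\mb N}$.
\item With $\mb T_X=\mb Tx_0$, the action map $\mb N\times\mb T_X\to\mb X^\circ$ is an isomorphism. A point $x$ lies in $\mb X^\circ$ if and only if $\theta_x\mb P$ is opposite to $\mb P$.
\item Over $\bar F$, the maximal $\theta$-split tori of a connected reductive group with involution $\theta$ are conjugate, and each lies in a $\theta$-stable maximal torus. A $\theta$-stable maximal torus contains one if and only if $\theta$ is trivial on the root space of every $\theta$-fixed root.
\end{enumerate}
\end{proposition}

Let $\La_G$ be the lattice of $F$-rational cocharacters of $\mb T$, let $\mf a=\La_G\otimes\mathbb R$, and let $W$ be the relative Weyl group. Fix an inner product on the real cocharacters of $\mb T_{\bar F}$ which is invariant under the absolute Weyl group, the Galois group and $\theta$. We use it to identify $\mf a$ with its dual. The half sums $\rho$ and $\rho_L$ of the positive absolute roots of $\mb G$ and $\mb L$ are Galois invariant, so they lie in $\mf a$. Put $\rho_P=\rho-\rho_L$.

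Let $\mf a_X\subset\mf a$ be the $(-1)$-eigenspace of $\theta$, and $\la\mapsto\bar\la$ the orthogonal projection onto it. Then $\rho_P\in\mf a_X$ and $\rho_L\perp\mf a_X$, and the roots vanishing on $\mf a_X$ are those of $\mb L$. The lattice $\La$ of Section \ref{subsec:setting} is the projection of $\La_G$. Let $\mf a_X^+$ be the cone of dominant elements of $\mf a_X$. We call its interior points, such as $\rho_P$, \emph{regular}. The little Weyl group is
\[
W_X=\{w\in W:\ w\mf a_X=\mf a_X,\ w\rho_L=\rho_L\}\cong N_W(\mf a_X)/W_L.
\]
It acts faithfully on $\mf a_X$ as a reflection group with chamber $\mf a_X^+$ \cite[Section 5]{HW}. We write $z^\mu$, $\mu\in\La$, for the monomials in $R$. For $z\in Z$ define $\re z\in\mf a_X$ by $|z^\mu|=q^{\langle\re z,\mu\rangle}$, and likewise for characters of $\La_G$. Then $Z^+=\{z:\re z\in\mf a_X^+\}$, and $W_XZ^+=Z$.

We use the same letter for a point of $T_X$ and for its class in $Y$. Define $\val:Y\to\mf a_X$ by $|\chi(y)|=q^{-\langle\chi,\val y\rangle}$ for $F$-rational characters $\chi$ of $\mb T_X$. This map has finite fibres, and $\val(\pi^\la y)=\bar\la+\val y$. We have $\delta(y)=q^{-2\langle\rho_P,\val y\rangle}$. Normalize the Haar measures by $\vol(K)=\vol(N_0)=1$, and put $Q=\vol(N_0\bar P_0)^{-1}$, the volume being taken in $K$. An invariant algebraic density on $\mb X$ gives a $G$-invariant measure, which we normalize so that for $T_0$-invariant $f$,
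\begin{equation}\label{eq:measure}
\int_Xf=Q^{-1}\sum_{y\in Y}\delta(y)^{-1}\int_Nf(ny)\,dn.
\end{equation}

Suppose that $\chi\in\mf a_X^+$ is twice an $F$-rational character of $\mb T$. Then there is a regular function $\Phi_\chi$ on $\mb X$, defined over $F$, with
\begin{equation}\label{eq:eigen}
\Phi_\chi(b^{-1}x)=\chi(b)\Phi_\chi(x)\quad(b\in\mb B),\qquad|\Phi_\chi(ny)|=q^{\langle\chi,\val y\rangle}.
\end{equation}
Namely, $\Phi_\chi(gx_0)$ is the highest matrix coefficient of $\theta(g)g^{-1}$ in the representation of highest weight $\chi/2$. The translates of $\Phi_\chi$ span an irreducible representation $V_\chi$ of highest weight $\chi$. If $\chi$ is regular, the zero set of $\Phi_\chi$ is exactly $\mb X\setminus\mb X^\circ$, by Proposition \ref{prop:structure}(3). We write $\Phi=\Phi_{4\rho_P}$.

\subsection{Hecke algebras}
Let $R_G=\C[\La_G]$, with basis $e^\la$, and let $h\mapsto\hat h$ be the Satake isomorphism $\cH\to R_G^W$. The ring $R_G$ acts on all $R$-modules through the surjection
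\begin{equation}\label{eq:res}
R_G\to R,\qquad e^\la\mapsto q^{\langle\rho_L,\la\rangle}z^{\bar\la},
\end{equation}
whose kernel we call $\mf q$. In particular $R$ is a finite $\cH$-module.

An indivisible relative root $\alpha$ gives a group $\mathrm{SL}_2$ or $\mathrm{SU}_3$ over an unramified extension of $F$, with residue field of order $q_\alpha$. Let $a_\alpha\in\La_G$ be the positive generator of the rational cocharacters of its torus, and let $u=e^{-a_\alpha}$. In these two cases put, respectively,
\begin{equation}\label{eq:c}
c_\alpha=\frac{1-q_\alpha^{-1}u}{1-u},\qquad c_\alpha=\frac{(1-q_\alpha^{-2}u)(1+q_\alpha^{-1}u)}{1-u^2};\qquad\text{and let}\quad c=\prod_{\alpha\text{ in }\mb N}c_\alpha.
\end{equation}
No denominator here lies in $\mf q$. The image of $c$ in $\cK$, also written $c$, is a power series with constant term $1$ in the $z^{-\bar a_\alpha}$.

Let $h_\la=1_{K\pi^\la K}$. If $\la$ is dominant with stabilizer $W_L$, Macdonald's formula \cite{Mac1,Cas} reads
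\begin{equation}\label{eq:mac}
\hat h_\la=q^{\langle\rho,\la\rangle}\sum_{w\in W/W_L}w\Big(e^\la\prod_{\alpha\text{ in }\mb N}c_\alpha\Big).
\end{equation}
His inversion formula says that for all $h\in\cH$ and all dominant $\la$,
\begin{equation}\label{eq:inv}
h(\pi^\la)=q^{-\langle\rho,\la\rangle}\cdot\Big(\text{coefficient of $e^\la$ in }\ \hat h\prod_{\alpha>0}c_\alpha^{-1}\Big),
\end{equation}
where the product is expanded in powers of the $e^{-a_\alpha}$.

For a smooth representation $\Pi$ of $B$, let $J(\Pi)$ be its space of $T_0U$-coinvariants, with $e^\la$ acting as $q^{\langle\rho,\la\rangle}\pi^\la$. The functor $J$ is exact. We write $\mathsf T_\la$ and $\mathsf T_s$ for the Iwahori-Hecke operators of $I\pi^\la I$ and $IsI$, and $e_K$ for averaging over $K$. The next statement summarizes the Bernstein presentation, see \cite{Cas,Lu,BuK}.

\begin{proposition}\label{prop:iwahori}
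Let $\Pi$ be a smooth representation of $G$.
\begin{enumerate}
\item The projection $\Pi^I\to J(\Pi)$ is bijective, so $R_G$ acts on $\Pi^I$. For dominant $\la$, the element $e^\la$ acts as $q^{-\langle\rho,\la\rangle}\mathsf T_\la$. The inverse $\mathsf T_\la^{-1}$ is supported on the sets $K\pi^{-\mu}K$ with $\mu$ dominant and $\mu\le\la$.
\item For $h\in\cH$ and $f\in\Pi^I$ we have $e_K(\hat hf)=h*e_Kf$.
\item For each simple reflection $s=s_\alpha$ there are Laurent polynomials $a,b$ in $e^{a_\alpha}$, independent of $\Pi$ and with nonconstant ratio, such that $(a\mathsf T_s-b)r=s(r)(a\mathsf T_s-b)$ for all $r\in R_G$.
\end{enumerate}
\end{proposition}

\subsection{Formal series}
We identify a function $\phi$ on $Y$ with the series $\sum_y\phi(y)[y]$. Say that $\phi$ has \emph{support bounded above} if, for each $\xi\in\mf a_X^+$, the function $\langle\xi,\val y\rangle$ is bounded above on the support of $\phi$. In that case, for regular $\xi$ there are $C,\varepsilon>0$ such that
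\begin{equation}\label{eq:cone}
\langle\xi,\val y\rangle\le C-\varepsilon|\val y|\qquad\text{whenever }\phi(y)\ne0.
\end{equation}
Fix a regular $\xi_0$ such that $\langle\xi_0,\cdot\rangle$ is injective on $\La$. The series $\sum a_\mu z^\mu$ having only finitely many terms with $\langle\xi_0,\mu\rangle$ above any given bound form a complete valued field $\hat\cK\supset\cK$. Functions with support bounded above lie in $\hat\cK\otimes_R\C[Y]$, and so does $\C(Y)$. Along a convergent sequence in this space, every coefficient is eventually constant.

Finally, fix a regular $\la_0\in\La_G\cap\mf a_X^+$. The phrase \emph{for large $\la$} will mean for $\la=m\la_0$ with $m$ large. If $w\in W\setminus W_L$, then $\langle\xi_0,w\la_0\rangle<\langle\xi_0,\la_0\rangle$, and hence
\begin{equation}\label{eq:tozero}
z^{\overline{w\la}-\la}\to0\quad\text{in $\hat\cK$ as }m\to\infty.
\end{equation}

\section{Reduced Points and the Adjoint Transform}\label{sec:E}

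\subsection{Reduced points}
The following lemma takes the place of a Cartan decomposition of $X$.

\begin{lemma}\label{lem:reduced}
Every $K$-orbit in $X$ contains a reduced point.
\end{lemma}

\begin{proof}
We use the following theorem of Knop and R\"ohrle \cite[Theorem 3.4]{KR}. Given a flat subgroup scheme of a split reductive group over a Dedekind domain, if one of its geometric fibres has a dense orbit on the flag variety, then all of them do.

Let $x\in X$, and let $\tilde{\mb H}$ be the schematic closure of $\mb H_x$ in $\mb G$. This is a flat subgroup scheme over $\mf o$. Let $\mb H'$ be the reduced identity component of its special fibre, a smooth connected group over $\mathbb F_q$. We apply the theorem over an unramified extension which splits $\mb G$. It shows that $\mb B_{\mathbb F_q}\times\mb H'$ has a dense orbit on $\mb G_{\mathbb F_q}$. By Lang's theorem this orbit has an $\mathbb F_q$-point, which we lift to $k\in K$.

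Let $\varphi$ be a scalar multiple of the function $g\mapsto\Phi(gx)$ which lies in $\mf o[\mb G]$ but not in $\pi\mf o[\mb G]$. On the generic fibre it is a left eigenfunction of $\mb B$ and is right invariant under $\tilde{\mb H}$. By flatness the same is true over $\mf o$. The reduction of $\varphi$ is nonzero, so it vanishes nowhere on the dense orbit. Hence $\varphi(bk)$ is a unit for every $b\in I$. In particular $\Phi(bkx)\ne0$, so $Ikx\subset X^\circ$.
\end{proof}

\subsection{The map $\cE$}
Let $V=C_c^\infty(X)^I$. Formula \eqref{eq:S} defines $\cR f$ for all $f\in V$. The integrals converge because orbits of a unipotent group on an affine variety are closed. By \eqref{eq:eigen}, $\cR f$ has support bounded above. The map $\cR$ factors through $J(C_c^\infty(X))$, and a change of variables shows that it is $R_G$-linear for the action \eqref{eq:res}. By Proposition \ref{prop:structure}, it restricts to an isomorphism $J(C_c^\infty(X^\circ))\to\C[Y]$. Inverting this gives an $R_G$-linear map
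\[
\iota:\C[Y]\cong J(C_c^\infty(X^\circ))\hookrightarrow J(C_c^\infty(X))\cong V.
\]
We have $\cR\iota=1$, and $\iota\cR f=f$ whenever $f\in V$ is supported in $X^\circ$. Define
\[
\cE=Q\,e_K\,\iota:\C[Y]\to M(X).
\]
Proposition \ref{prop:iwahori}(2) gives $\cE(\hat h\phi)=h*\cE\phi$.

\begin{proposition}\label{prop:onto}
If $x$ is reduced, then $\cE\phi_x=1_{Kx}/\vol(Kx)$. In particular $\cE$ is surjective.
\end{proposition}

\begin{proof}
By \eqref{eq:measure} and \eqref{eq:phi}, $\cR1_{Ix}=Q\vol(Ix)\phi_x$. Since $Ix\subset X^\circ$, this gives $Q\iota\phi_x=1_{Ix}/\vol(Ix)$. Now average over $K$. Surjectivity follows from Lemma \ref{lem:reduced}.
\end{proof}

To compare $\cE$ with $\cS$, we move points far out in the direction $\la_0$.

\begin{lemma}\label{lem:contract}
Let $y\in T_X$, and let $\Omega\subset X$ be compact. For large $\la$ we have:
\begin{enumerate}
\item $N_0\bar P_0\pi^\la y=I\pi^\la y=N_0T_0\pi^\la y$.
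\item If $k\in K$ and $\pi^\la y\in k\pi^\la\Omega$, then $k\in N_0\bar P_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $N_0T_0y$ is a neighbourhood of $y$, and $\pi^{-\la}\bar N_0\pi^\la$ shrinks to the identity. Therefore $\bar N_0\pi^\la y\subset\pi^\la N_0T_0y\subset N_0T_0\pi^\la y$. The group $L_0$ normalizes $N_0$ and acts on $T_X$ through $T_0$. Since $N_0T_0\subset I\subset N_0\bar P_0=N_0L_0\bar N_0$, the claim follows.

(2) Let $\chi=4\rho_P$, and let $\mathrm{ev}:X\to V_\chi^*$ be the equivariant evaluation map. Let $\ell\in V_\chi^*$ be the lowest weight vector with $\ell(\Phi)=1$. The line through $\ell$ has stabilizer $\bar{\mb P}$, and it is the whole eigenspace of $\la_0$ for the least eigenvalue. Hence
\[
\pi^{\langle\chi,\la\rangle}\,\mathrm{ev}(\pi^\la x)\to\Phi(x)\ell
\]
uniformly on compact sets. If $k\pi^\la x=\pi^\la y$ with $x\in\Omega$, then $\Phi(x)k\ell=\Phi(y)\ell+o(1)$, uniformly in $k$ and $x$. As $\Phi(y)\ne0$, the point $k\bar P$ tends to the base point of $G/\bar P$. So eventually $k\in N_0\bar P\cap K=N_0\bar P_0$.
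\end{proof}

Part (1) of the lemma shows that for fixed $y$ and large $\la$, the point $\pi^\la y$ is reduced and
\begin{equation}\label{eq:deep}
\iota[\pi^\la y]=\delta(\pi^\la y)^{1/2}\,1_{I\pi^\la y},\qquad\vol(I\pi^\la y)=Q^{-1}\delta(\pi^\la y)^{-1}.
\end{equation}
Below, $\langle\cdot,\cdot\rangle$ also denotes the Hermitian products of $L^2(X)$ and $\ell^2(Y)$.

\begin{proposition}\label{prop:adjoint}
For $f\in M(X)$, the series $\cS f$ has support bounded above, and $\cS(h*f)=\hat h\,\cS f$. For all $\phi\in\C[Y]$ we have $\langle\cS f,\phi\rangle=\langle f,\cE\phi\rangle$.
\end{proposition}

\begin{proof}
Define $\cS'f(y)=\langle f,\cE[y]\rangle=Q\langle f,\iota[y]\rangle$. We prove the first two assertions for $\cS'$, and then show that $\cS'=\cS$.

The adjoint of $h$ on $L^2(X)$ is $h^*(g)=\overline{h(g^{-1})}$. The longest element of $W_L$ fixes $\hat h$, acts trivially on $\mf a_X$, and negates $\rho_L$. So the images of $\hat h$ and $\widehat{h^*}$ under \eqref{eq:res} are adjoint on $\ell^2(Y)$. This gives $\cS'(h*f)=\hat h\,\cS'f$.

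Next we bound the support (compare \cite{BzK,SV}). Suppose $\cS'f(y)\ne0$. For large $\la$, the function $\iota[y]=e^{-\la}\iota[\pi^\la y]$ is a multiple of $\mathsf T_\la^{-1}1_{I\pi^\la y}$. By Proposition \ref{prop:iwahori}(1), $\pi^\la y=gx$ for some $x$ in the support of $f$ and some $g\in K\pi^\mu K$ with $\mu\le\la$ dominant. For $\chi$ as in \eqref{eq:eigen}, the norm of $g^{-1}$ on $V_\chi$ is $O(q^{\langle\chi,\la\rangle})$. Hence
\[
q^{\langle\chi,\la+\val y\rangle}=|(g^{-1}\Phi_\chi)(x)|\le C\,q^{\langle\chi,\la\rangle},
\]
where $C$ depends only on $f$ and $\chi$. Such $\chi$ generate the cone $\mf a_X^+$, so $\cS'f$ has support bounded above.

Now fix $y$. By \eqref{eq:deep}, for large $\la$ we have
\begin{equation}\label{eq:asymp}
\cS'f'(\pi^\la y)=\delta(\pi^\la y)^{-1/2}f'(\pi^\la y)\qquad\text{for all }f'\in M(X).
\end{equation}
We apply this to $f'=h_\la*f$. By Lemma \ref{lem:contract}(2), the only cosets $gK\subset K\pi^\la K$ with $f(g^{-1}\pi^\la y)\ne0$ have the form $n\pi^\la K$ with $n\in N_0/\pi^\la N_0\pi^{-\la}$. So for large $\la$,
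\[
(h_\la*f)(\pi^\la y)=\int_{\pi^{-\la}N_0\pi^\la}f(ny)\,dn=\int_Nf(ny)\,dn.
\]
Substituting in \eqref{eq:asymp}, we find that $\cR f(y)$ is the coefficient of $[y]$ in $q^{-\langle\rho,\la\rangle}z^{-\la}\hat h_\la\,\cS'f$. By \eqref{eq:mac} and \eqref{eq:tozero}, the factor $q^{-\langle\rho,\la\rangle}z^{-\la}\hat h_\la$ tends to $c$ in $\hat\cK$. Hence $\cR f=c\,\cS'f$, as required.
\end{proof}

\section{The Weyl Group Action}\label{sec:W}

By a \emph{binomial} we mean an element $z^\mu-a$ of $R$ with $\mu\ne0$ and $a\in\C^\times$.

\begin{lemma}\label{lem:rational}
There is $D\in R_G$, whose image in $R$ is a nonzero multiple of a product of binomials, such that $DV\subset\iota\C[Y]$. Consequently $\cR$ induces an isomorphism from the localization $V_{\mf q}$ to $\C(Y)$. Each $\cS f$ lies in $\C(Y)$, and has a product of binomials as a denominator.
\end{lemma}

\begin{proof}
Since $J$ is exact, $V/\iota\C[Y]$ has a finite filtration with quotients $J(C_c^\infty(Bx))$, one for each $B$-orbit in $X\setminus X^\circ$. Choose $x$ with $\theta_x\mb T=\mb T$, and put $\nu=\la_0+\theta_x\la_0$. Then $\pi^\nu$ fixes $x$.

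The space $C_c^\infty(Bx)$ is a quotient of $C_c^\infty(B)$ on which right translation by $\pi^\nu$ is a nonzero scalar. On the $U$-coinvariants of $C_c^\infty(B)$, left translation by $\pi^\nu$ is a scalar multiple of the inverse of this right translation, because $T$ is commutative. So $e^\nu$ acts on $J(C_c^\infty(Bx))$ by a nonzero scalar $a$.

On $\mb T$, the involution $\theta_x$ differs from $\theta$ by an element of the absolute Weyl group, so it is an isometry of $\mf a$. If $\theta_x\la_0=-\la_0$, then $\theta_x\mb P=\bar{\mb P}$ and $x\in X^\circ$, which is excluded. Hence $\langle\nu,\la_0\rangle>0$, and $\bar\nu\ne0$. We take $D$ to be the product of the elements $e^\nu-a$ over the orbits. The other claims follow from $\cR\iota=1$ and \eqref{eq:c}.
\end{proof}

Call an additive map $A$ of $\C(Y)$ \emph{$w$-semilinear} if $A(r\phi)=w(r)A\phi$ for all $r\in\cK$.

\begin{proposition}\label{prop:action}
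There is a unique semilinear action $w\mapsto S_w$ of $W_X$ on $\C(Y)$ which fixes $\cS M(X)$ pointwise. The set $\cS M(X)$ spans $\C(Y)$ over $\cK$, and
\begin{equation}\label{eq:SE}
\cS\cE=\sum_{w\in W_X}S_w.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Let $s=s_\alpha\in W$ be simple, with $a,b$ as in Proposition \ref{prop:iwahori}(3). The operator $\mathsf T_s$ acts on $M(X)$ by a scalar $q_s$. So $a\mathsf T_s-b$ acts there by $q_sa-b$, which is a nonzero Laurent polynomial in $e^{a_\alpha}$. Let $\mf q'\subset R_G$ be a prime ideal modulo which $e^{a_\alpha}$ is not constant. Then $(q_sa-b)^{-1}(a\mathsf T_s-b)$ defines an $s$-semilinear map $V_{\mf q'}\to V_{s\mf q'}$. It sends the class of each $f\in M(X)$ to the class of $f$.

Now take a reduced word in $W$ for $w\in W_X$. Since $w$ preserves the positive roots of $\mb L$, every inversion $\alpha$ of $w$ is a root of $\mb N$. For such a root, $e^{a_\alpha}$ is not constant modulo $\mf q$. So the maps above can be composed along the word, starting from $V_{\mf q}$ and ending at $V_{w\mf q}=V_{\mf q}$. By Lemma \ref{lem:rational} we obtain a $w$-semilinear map $\tau_w$ of $\C(Y)$ which fixes $\cR M(X)$. Then $S_w=c^{-1}\circ\tau_w\circ c$ fixes $\cS M(X)$.

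\emph{Step 2: decomposition of $\cS\cE$.} The zero set of $\mf q$ is the coset $q^{\rho_L}Z$, whose stabilizer in $W$ is $W_X$. By the theory of decomposition groups, the image of $\cH\cong R_G^W$ in $R$ has fraction field $\cK^{W_X}$. The map $\cS\cE$ is $\cH$-linear, so it extends to a $\cK^{W_X}$-linear endomorphism of $\C(Y)$. By Galois theory, such an endomorphism is uniquely a sum $\sum_wA_w$ with $A_w$ $w$-semilinear.

We claim that $A_1=1$. Fix $y,y'\in T_X$. By \eqref{eq:deep} and \eqref{eq:asymp}, for large $\la$,
\[
(\cS\cE[\pi^\la y])(\pi^\la y')=Q\,\frac{\delta(y)^{1/2}}{\delta(y')^{1/2}}\,\vol\{k\in K:\ k\pi^\la y'\in N_0T_0\pi^\la y\}.
\]
By Lemma \ref{lem:contract}, the last set is $N_0\bar P_0$ if $y=y'$ in $Y$, and is empty otherwise. So the coefficients of $z^{-\la}\cS\cE(z^\la[y])$ stabilize to those of $[y]$. This element also equals $\sum_wz^{w\la-\la}A_w[y]$, which tends to $A_1[y]$ by \eqref{eq:tozero}. The claim follows.

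\emph{Step 3: the group law.} By Step 1, $S_w\cS\cE=\cS\cE$. Comparing semilinear components gives $S_wA_{w'}=A_{ww'}$. Taking $w'=1$ gives $S_w=A_w$, which proves \eqref{eq:SE}. It then follows that $S_wS_{w'}=S_{ww'}$ and $S_1=1$. By \eqref{eq:SE}, the invariants of this action are spanned over $\cK^{W_X}$ by $\cS M(X)$. They span $\C(Y)$ over $\cK$ by Galois descent, and this gives uniqueness.
\end{proof}

Choose representatives for the $\La$-orbits in $Y$. This identifies $\C[Y]$ with $R^d$, and $\ell^2(Y)$ with $L^2(Z^1,\C^d)$. We can then write $(S_w\phi)(z)=m_w(z)\phi(w^{-1}z)$, where $m_w$ is a matrix of rational functions.

\begin{proposition}\label{prop:unitary}
The matrix $m_w(z)$ is unitary for almost all $z\in Z^1$.
\end{proposition}

\begin{proof}
Complex conjugation on $Z^1$ preserves rational functions. So $S_w$ has a formal adjoint $S_w^*$ for integration over $Z^1$, and this is a $w^{-1}$-semilinear map of $\C(Y)$. Choose a nonzero $D\in R^{W_X}$ which clears the denominators of all the $S_w$ and $S_w^*$. For $\phi,\phi'\in D\,\C[Y]$, Proposition \ref{prop:adjoint} and \eqref{eq:SE} give
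\[
\Big\langle\sum_wS_w\phi,\phi'\Big\rangle=\langle\cE\phi,\cE\phi'\rangle=\Big\langle\phi,\sum_wS_w\phi'\Big\rangle.
\]
The outer terms involve only Laurent polynomials, so they are integrals over $Z^1$. Hence $\sum_wS_w=\sum_wS_w^*$. Comparing semilinear components gives $S_w^*=S_{w^{-1}}=S_w^{-1}$.
\end{proof}

Let $s\in W_X$ be the reflection in a wall of $\mf a_X^+$. Let $\mb G_s\mb N_s\supset\mb P$ be the parabolic subgroup whose Levi factor $\mb G_s$ has as roots those which vanish on this wall. The group $\mb G_s$ is $\theta$-stable. The symmetric space $\mb X_s=\mb G_sx_0$ has the same $Y$ and $\La$ as $\mb X$, and its little Weyl group is $\{1,s\}$.

\begin{proposition}\label{prop:rankone}
The operators $S_s$ for $X$ and for $X_s$ are equal.
\end{proposition}

\begin{proof}
The action map $N_s\times X_s\to X$ is an open embedding. Normalized integration over $N_s$ therefore identifies $C_c^\infty(X_s)$ with a $G_s$-submodule of the normalized Jacquet module of $C_c^\infty(X)$ along $N_s$. By Proposition \ref{prop:iwahori}(1) for $G$ and for $G_s$, the space $V$ projects bijectively onto the $(I\cap G_s)$-invariants of this Jacquet module. The projection commutes with $R_G$. It also commutes with $\mathsf T_{s'}$ for each simple reflection $s'$ of $\mb G_s$, since $Is'I/I$ has representatives in $\mb G_s(\mf o)$.

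Thus the space $V$ for $X_s$ embeds in the one for $X$, compatibly with $\iota$ and with all the operators used to build $\tau_s$. The two maps $\tau_s$ therefore agree. The ratio of the two factors $c$ is the product of the $c_\alpha$ over the roots of $\mb N_s$, and this is $s$-invariant.
\end{proof}

\section{Poles of the Satake Transform}\label{sec:poles}

\subsection{A volume estimate}
Following the idea of Benoist and Kobayashi \cite{BK}, we compare volume growth on $H$ and on $G$. Let $\mf g=\mf h\oplus\mf s$ be the eigenspace decomposition of $\theta$. Let $u$ be a real cocharacter of a torus in $\mb H_{\bar F}$. Its length $|u|$ is defined by conjugating it into $\mb T$. Write $r_{\mf h}(u)$ and $r_{\mf s}(u)$ for the sums of its positive eigenvalues on $\mf h$ and $\mf s$, and put
\[
\beta(u)=\tfrac12\big(r_{\mf h}(u)-r_{\mf s}(u)\big).
\]
The next proof is modelled on the use of $2\rho_c-\rho$ in Vogan's theory of lowest $K$-types \cite{Vog}.

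\begin{lemma}\label{lem:rho}
For all $u$ we have $\beta(u)\le|\rho_L|\,|u|$.
\end{lemma}

\begin{proof}
We work over $\bar F$. The function $\beta(u)-|u|^2/2$ attains a maximum, say at $v$. By homogeneity it is enough to show that the maximum is $|\rho_L|^2/2$.

Let $\mb C$ be the centralizer in $\mb G$ of the smallest torus of which $v$ is a real cocharacter. This is a $\theta$-stable Levi subgroup. Choose a $\theta$-stable maximal torus $\mb T'\subset\mb C$ containing a maximal $\theta$-split torus of $\mb C$. Then $v$ is a $\theta$-fixed real cocharacter of $\mb T'$. Let $\Psi$ be the system of $\theta$-fixed roots of $\mb T'$ in $\mb G$. For $\alpha\in\Psi$, let $\varepsilon_\alpha=\pm1$ be the eigenvalue of $\theta$ on the root space. A pair of distinct roots $\{\alpha,\theta\alpha\}$ contributes equally to $\mf h$ and $\mf s$. So for $\theta$-fixed real cocharacters $u$ of $\mb T'$,
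\[
\beta(u)=\frac12\sum_{\alpha\in\Psi}\varepsilon_\alpha\max(\alpha(u),0).
\]

Every $\alpha\in\Psi$ with $\alpha(v)=0$ is a root of $\mb C$, so it has $\varepsilon_\alpha=1$ by Proposition \ref{prop:structure}(4). If there were such a root, then for small $t$ we would have
\[
\beta(v+t\alpha^\vee)+\beta(v-t\alpha^\vee)-2\beta(v)\ge|t|.
\]
The quadratic term changes only by $O(t^2)$, so this contradicts maximality. Hence $v$ determines a positive system $\Psi^+$, with half sum $\rho_\Psi$.

Near $v$, the function $\beta$ is the linear form $\rho_\Psi-\eta$, where $\eta$ is the sum of the $\alpha\in\Psi^+$ with $\varepsilon_\alpha=-1$. Maximality gives $v=\rho_\Psi-\eta$. For each simple root $\alpha$ of $\Psi^+$ we get $0<\langle v,\alpha^\vee\rangle=1-\langle\eta,\alpha^\vee\rangle$, so the integer $\langle\eta,\alpha^\vee\rangle$ is at most $0$. As $\eta$ is a sum of positive roots, $\langle\eta,\eta\rangle\le0$. Thus $\eta=0$, and every $\varepsilon_\alpha$ equals $1$. By Proposition \ref{prop:structure}(4), $\Psi$ is conjugate to the root system of $\mb L$. So $|v|=|\rho_\Psi|=|\rho_L|$, and the maximum is $|v|^2/2=|\rho_L|^2/2$.
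\end{proof}

For $h\in\cH$ and $\sigma>0$, let $\|h\|_\sigma$ be the supremum of $|\hat h(\chi)|$ over the characters $\chi$ of $\La_G$ with $|\re\chi|\le\sigma$.

\begin{lemma}\label{lem:bound}
Let $f,f'\in M(X)$ and $\sigma>|\rho_L|$. There is a constant $C$ such that $|\langle f,h*f'\rangle|\le C\|h\|_\sigma$ for all $h\in\cH$.
\end{lemma}

\begin{proof}
The series $\prod_{\alpha>0}c_\alpha^{-1}$ converges and is bounded on the characters with dominant real part. For dominant $\la$, compute the coefficient in \eqref{eq:inv} by integrating over $\re\chi=\sigma\la/|\la|$, or over $\re\chi=0$ if $\la=0$. This gives
\begin{equation}\label{eq:decay}
|h(\pi^\la)|\le C_1\|h\|_\sigma\,q^{-\langle\rho,\la\rangle-\sigma|\la|}.
\end{equation}
It suffices to bound $(h*1_{Kx})(x')$ for fixed $x,x'\in X$. This vanishes unless $x'=gx$ for some $g\in G$, and it is then a fixed multiple of $\int_{H_x}h(gg')\,dg'$.

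By the Cartan decomposition, $H_x$ is a union of sets $\Omega\pi^\nu\Omega$. Here $\Omega$ is a fixed compact set, $\nu$ runs over the cocharacters of a maximal split torus of $\mb H_x$, and $\Omega\pi^\nu\Omega$ has volume $O(q^{r_{\mf h}(\nu)})$. (We use the notation of Lemma \ref{lem:rho} for $\theta_x$, which is conjugate to $\theta$ over $\bar F$.) Let $\nu^+\in\La_G$ be the dominant conjugate of $\nu$. Each element of $g\Omega\pi^\nu\Omega$ lies in some $K\pi^\la K$ with $\la$ dominant and $\la-\nu^+$ bounded. Also $2\langle\rho,\nu^+\rangle=r_{\mf h}(\nu)+r_{\mf s}(\nu)$. So by \eqref{eq:decay} the integral is at most
\[
C_2\|h\|_\sigma\sum_\nu q^{\beta(\nu)-\sigma|\nu|}.
\]
The sum converges by Lemma \ref{lem:rho}.
\end{proof}

\subsection{Regularity on the dominant chamber}

\begin{proposition}\label{prop:poles}
For $f\in M(X)$, the rational function $\cS f$ has no pole on $Z^+$. For all $\phi\in\C[Y]$,
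\begin{equation}\label{eq:contour}
\langle f,\cE\phi\rangle=\int_{Z^1}\langle\cS f(z),\phi(z)\rangle_{\C^d}\,dz.
\end{equation}
\end{proposition}

\begin{proof}
We first show that the coefficients of $\cS f$ grow subexponentially. Let $\varepsilon>0$ and $\sigma=(|\rho_L|^2+\varepsilon^2)^{1/2}$. Choose generators $b_1=1,b_2,\ldots,b_l$ of the $\cH$-module $R$, and define a seminorm on $R$ by
\[
\|r\|=\inf\Big\{\sum_i\|h_i\|_\sigma:\ r=\sum_i\hat h_ib_i\Big\}.
\]
Lemma \ref{lem:bound}, applied with $f'=\cE(b_i[y])$, shows that for fixed $y$,
\begin{equation}\label{eq:coeff}
|\langle\cS f,z^\mu[y]\rangle|=|\langle f,\cE(z^\mu[y])\rangle|\le C\|z^\mu\|\qquad(\mu\in\La).
\end{equation}

The seminorm is submultiplicative up to a constant, so the completion of $R$ is a commutative Banach algebra. A character of this algebra gives a point $z\in Z$, and the character $\chi=q^{\rho_L}z$ of $\La_G$ satisfies $|\hat h(\chi)|=O(\|h\|_\sigma)$. Take $\hat h=\sum_{w\in W}e^{mw\la}$ for any $\la\in\La_G$, and take the upper limit of $m$th roots. This gives $\langle\re\chi,\la\rangle\le\sigma|\la|$, and so $|\rho_L+\re z|\le\sigma$. Since $\rho_L\perp\mf a_X$, we get $|\re z|\le\varepsilon$. Now apply the spectral radius formula to $z^{\pm\mu_j}$, where $(\mu_j)$ is a basis of $\La$. It gives
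\[
\|z^\mu\|=O\big(q^{2\varepsilon\sum_j|n_j||\mu_j|}\big)\qquad\text{for }\mu=\sum_jn_j\mu_j.
\]
As $\varepsilon$ is arbitrary, \eqref{eq:coeff} proves subexponential growth. By \eqref{eq:cone}, the series $\cS f$ converges locally uniformly where $\re z$ is regular, so it has no pole there.

By Lemma \ref{lem:rational}, each polar divisor $\mathcal D$ of $\cS f$ is a translate of a subtorus. So $\re\mathcal D$ is an affine hyperplane, and we have shown that it misses the interior of $\mf a_X^+$. Suppose that it contains $0$. Then $\mathcal D\cap Z^1$ is Zariski dense in $\mathcal D$, so $\cS f$ is not essentially bounded on $Z^1$. But $\cS f=\sum_wS_w\phi'$ for some $\phi'\in\C[Y]$, by Proposition \ref{prop:onto} and \eqref{eq:SE}, and this is bounded by Proposition \ref{prop:unitary}. Hence $0\notin\re\mathcal D$. An affine hyperplane which avoids $0$ and meets the cone $\mf a_X^+$ also meets its interior. So $\mathcal D$ misses $Z^+$.

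Finally, the coefficients of $\cS f$ are Cauchy integrals over $\re z=t\rho_P$ for any $t>0$. We may let $t\to0$, and then Proposition \ref{prop:adjoint} gives \eqref{eq:contour}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is contained in Propositions \ref{prop:adjoint} and \ref{prop:action} and Lemma \ref{lem:rational}. Write $\Sigma=\sum_wS_w$.

The map $\cS$ is injective because its adjoint $\cE$ is surjective. Its image is $\Sigma\,\C[Y]$, and by Proposition \ref{prop:poles} this lies in the space $M'$ on the right side of (2). Conversely, take finitely many elements $\phi_i\in M'$, and consider the ideals
\[
\mf d=\{r\in R:\ r\phi_i\in\C[Y]\text{ for all }i\}\subset R,\qquad\mf d'=\Big\{\sum_ww(r):\ r\in\mf d\Big\}\subset R^{W_X}.
\]
Let $z\in Z^+$. Since the $\phi_i$ are regular at $z$, there is $r\in\mf d$ which equals $1$ at $z$ and vanishes at the other points of $W_Xz$. Then $\sum_ww(r)$ is nonzero at $z$. As $W_XZ^+=Z$, the ideal $\mf d'$ has no zeros, so it contains $1$. Choose $r\in\mf d$ with $\sum_ww(r)=1$. Since $\phi_i$ is invariant,
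\begin{equation}\label{eq:split}
\Sigma(r\phi_i)=\sum_ww(r)\,\phi_i=\phi_i.
\end{equation}
Thus $\phi_i\in\Sigma\,\C[Y]$, which proves (2).

For (3), reduced points exist by Lemma \ref{lem:reduced}. The first formula follows by applying $\cS$ to Proposition \ref{prop:onto}. The second is \eqref{eq:contour} with $f=\cE\phi_x$ and $\phi=\phi_x$.

For (4), Proposition \ref{prop:unitary} shows that $|W_X|^{-1}\Sigma$ is the orthogonal projection of $L^2(Z^1,\C^d)$ onto the invariants. Write $f'\in M(X)$ as $\cE\phi$. Then \eqref{eq:contour} gives
\[
\langle f,f'\rangle=\frac1{|W_X|}\int_{Z^1}\langle\cS f,\Sigma\phi\rangle_{\C^d}\,dz=\frac1{|W_X|}\int_{Z^1}\langle\cS f,\cS f'\rangle_{\C^d}\,dz.
\]
Since $\C[Y]$ is dense in $\ell^2(Y)$, the image $\Sigma\,\C[Y]$ is dense in the invariants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CM}]
The map $\Sigma:\C[Y]\to M'$ is $R^{W_X}$-linear and surjective, so $M'$ is finitely generated over $R^{W_X}$. Apply \eqref{eq:split} to a set of generators. Then multiplication by $r$ is an $R^{W_X}$-linear right inverse of $\Sigma$. So $M(X)\cong M'$ is a direct summand of $\C[Y]\cong R^d$.

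The ring $R$ is regular and finite over $\cH$. Hence $R^d$ and its nonzero direct summands are Cohen-Macaulay $\cH$-modules of dimension $\dim R$. If $R^{W_X}$ is regular, then $R$ is projective over it, and so is $M(X)$. Its rank is the dimension of $\C(Y)^{W_X}$ over $\cK^{W_X}$, which is $d$.
\end{proof}

\section{The Symmetric Hall Module}\label{sec:sym}

We now take $\mb G=\GL_n$, $\theta(g)=(g^t)^{-1}$ and $\mb H=\mathrm O_n$, so that $X=X_n$. Here $\mb P=\mb B$ is upper triangular, $\La=\Z^n$ acts on $Y$ by $a_i\mapsto\pi^{2\mu_i}a_i$, and
\[
d=[F^\times:F^{\times2}]^n,\qquad c=\prod_{i<j}\frac{z_i-q^{-1}z_j}{z_i-z_j}.
\]

\begin{proof}[Proof of Theorem \ref{thm:sym}(1)]
By Proposition \ref{prop:rankone} we may assume that $n=2$. Let $x\in X_2$ have determinant $\Delta$, and write $x[v]=v^txv$ and $\eta=\omega_2/\omega_1$. For small $|\eta(\pi)|$, put
\[
\zeta_x(\eta)=\int_{\mf o^2}\eta(x[v])\,|x[v]|^{-1/2}\,dv.
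\]
The matrix $kxk^t$ has $a_2=x[v]$, where $v$ is the last row of $k$, and $a_1a_2\in\Delta\mf o^{\times2}$. By \eqref{eq:measure}, $\cR1_{Kx}(\omega)$ is therefore a constant times $\omega_1(\Delta)$ times the same integral taken over primitive vectors only. That integral equals $(1-q^{-1}\eta(\pi)^2)\zeta_x(\eta)$. Dividing by $c$, we get
\begin{equation}\label{eq:binary}
\cS1_{Kx}(\omega_1,\omega_2)=C_x\,\omega_1(\Delta)\,(1-\eta(\pi)^2)\,\zeta_x(\eta),
\end{equation}
where $C_x$ does not depend on $\omega$.

Identify $F^2$ with $E=F[\epsilon]/(\epsilon^2+\Delta)$ in such a way that $x[v]=a\Nm(v)$ for some $a\in F^\times$. Let $\mf L\subset E$ be the image of $\mf o^2$. Comparing Gram determinants shows that a basis of $\mf L$ has determinant $\pm a^{-1}$ with respect to the basis $(1,\epsilon)$. So with $b=a/(2\epsilon)$, the alternating form $\Tr(b\bar vv')$ is perfect on $\mf L$. The self-dual Fourier transform of $1_{\mf L}$ for $\psi\circ\Tr$ is therefore $|\Nm b|^{-1/2}1_{b\bar{\mf L}}$, and $\Nm b=a^2/(4\Delta)$.

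Put $\zeta(\varphi,\eta)=\int_E\varphi(v)\eta(\Nm v)|\Nm v|^{-1/2}dv$. Tate's functional equation is $\zeta(\hat\varphi,\eta^{-1})=\gamma\,\zeta(\varphi,\eta)$, where $\gamma$ is the factor in \eqref{eq:Gamma}. For $\varphi=1_{\mf L}$ it gives
\[
\gamma\,\zeta(1_{\mf L},\eta)=\eta(4\Delta/a^2)\,\zeta(1_{\mf L},\eta^{-1}).
\]
Since $\zeta_x(\eta)$ is a constant multiple of $\eta(a)\zeta(1_{\mf L},\eta)$, this says that $\gamma\,\zeta_x(\eta)=\eta(4\Delta)\zeta_x(\eta^{-1})$. Substituting in \eqref{eq:binary} yields
\[
\cS1_{Kx}(\omega_1,\omega_2)=\Gamma_\Delta(\eta)\,\cS1_{Kx}(\omega_2,\omega_1).
\]
The factor $\Gamma_\Delta$ depends only on the square class of $\Delta$, so the formula in the theorem defines an $s_1$-semilinear map of $\C(Y)$. We have just shown that this map fixes every $\cS1_{Kx}$. These span $\C(Y)$ by Proposition \ref{prop:action}, so the map is $S_{s_1}$.
\end{proof}

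\begin{proof}[Proof of Theorem \ref{thm:sym}(2)]
Here $\cH\cong R^{W_X}=\C[e_1,\ldots,e_{n-1},e_n^{\pm1}]$, where the $e_i$ are the elementary symmetric polynomials. By Corollary \ref{cor:CM}, $M(X_n)$ is projective of rank $d$. Finitely generated projective modules over this ring are free \cite{Swan}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}(3)]
Let $f_{\mathsf A}\in M(X_n)$ be the indicator function of the integral matrices with cokernel $\mathsf A$. By Theorem \ref{thm:main}(3), $P_{\mathsf A}=\cS f_{\mathsf A}$.

The $f_{\mathsf A}$ have disjoint supports, and $f_{\mathsf A}=0$ if $\mathsf A$ needs more than $n$ generators. Otherwise write $\mathsf A=\bigoplus_{i\le r}\mf o/\pi^{\la_i}\mf o$ with all $\la_i\ge1$ and $r\le n$. Lift its Gram matrix to a symmetric matrix $\beta$ over $F$. Since the pairing is perfect, $\pi^\la\beta\in\GL_r(\mf o)$. Then $\beta^{-1}\oplus1_{n-r}$ is integral with cokernel $\mathsf A$, so $f_{\mathsf A}\ne0$. As $\cS$ is injective, this proves linear independence.

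We count cosets as \cite{SVP} does for the other pairings. Write $g^{-t}=(g^t)^{-1}$, so that
\[
(h_\mu*f_{\mathsf B})(x)=\sum_{gK\subset K\pi^\mu K}f_{\mathsf B}(g^{-1}xg^{-t}).
\]
If $g^{-1}xg^{-t}$ is integral, then $x\mf o^n\subset g\mf o^n$, and in particular $x$ is integral. The cosets with $x\mf o^n\subset g\mf o^n$ correspond bijectively to the submodules $A'=g\mf o^n/x\mf o^n$ of $\cok(x)$ of cotype $\mu$. We have $A'^\perp=xg^{-t}\mf o^n/x\mf o^n$. So $A'^\perp\subset A'$ exactly when $g^{-1}xg^{-t}$ is integral, and in that case $g$ induces an isometry $\cok(g^{-1}xg^{-t})\to A'/A'^\perp$. Hence
\[
h_\mu*f_{\mathsf B}=\sum_{\mathsf A}G^{\mathsf A}_{\mu,\mathsf B}f_{\mathsf A}.
\]
Now apply $\cS$, and use $\hat h_\mu=q^{\langle\rho,\mu\rangle}P_\mu(z_1,\ldots,z_n;q^{-1})$ \cite[Chapter V]{Mac2}.
\end{proof}

\begin{example}
By the Cauchy-Binet formula, $x=\mathrm{diag}(a_1,\ldots,a_n)$ is reduced when $|a_1|\le\cdots\le|a_n|$. For odd $p$ these points meet every orbit, and $\phi_x=\delta(a)^{1/2}[a]$. For $p=2$ the sum \eqref{eq:phi} can have several terms. Let $F=\Q_2$ and $n=2$, and let $x$ be the identity matrix. Then $\phi_x=\frac12([1,1]+[5,5])$ and $E=\Q_2(\sqrt{-1})$. If $\eta(5)=1$, then $\eta\circ\Nm$ is unramified, and with $t=\eta(2)$ we find $\Gamma_1(\eta)=(2^{-1/2}t-t^2)/(1-2^{-1/2}t)$. Therefore
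\[
\phi_x+S_{s_1}\phi_x=\frac{1+\eta(5)}2\cdot\frac{1-t^2}{1-2^{-1/2}t}.
\]
This agrees with \eqref{eq:binary}, in which $\zeta_x$ is the zeta integral of $\Z_2[\sqrt{-1}]$.
\end{example}

\begin{thebibliography}{99}
\bibitem{BK} Y. Benoist and T. Kobayashi, Tempered reductive homogeneous spaces, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{BzK} R. Bezrukavnikov and D. Kazhdan, Geometry of second adjointness for $p$-adic groups, \emph{Represent. Theory} 19 (2015).
\bibitem{BuK} C. Bushnell and P. Kutzko, Smooth representations of reductive $p$-adic groups: structure theory via types, \emph{Proc. London Math. Soc.} 77 (1998).
\bibitem{Cas} W. Casselman, The unramified principal series of $p$-adic groups I. The spherical function, \emph{Compositio Math.} 40 (1980).
\bibitem{CZ} M. Corato-Zanarella, Spherical functions of symmetric forms and a conjecture of Hironaka, arXiv:2311.00147.
\bibitem{Del} P. Delorme, Neighborhoods at infinity and the Plancherel formula for a reductive $p$-adic symmetric space, \emph{Math. Ann.} 370 (2018).
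\bibitem{DHS} P. Delorme, P. Harinck and Y. Sakellaridis, Paley-Wiener theorems for a $p$-adic spherical variety, \emph{Mem. Amer. Math. Soc.} 269 (2021).
\bibitem{HW} A. G. Helminck and S. P. Wang, On rationality properties of involutions of reductive groups, \emph{Adv. Math.} 99 (1993).
\bibitem{Hi1} Y. Hironaka, Spherical functions of Hermitian and symmetric forms I, II, III, \emph{Japan. J. Math.} 14 (1988), 15 (1989), and \emph{T\^ohoku Math. J.} 40 (1988).
\bibitem{Hi2} Y. Hironaka, Spherical functions and local densities on Hermitian forms, \emph{J. Math. Soc. Japan} 51 (1999).
\bibitem{HK} Y. Hironaka and Y. Komori, Spherical functions on the space of $p$-adic unitary Hermitian matrices, arXiv:1207.6189.
\bibitem{HS} Y. Hironaka and F. Sato, Spherical functions and local densities of alternating forms, \emph{Amer. J. Math.} 110 (1988).
\bibitem{KR} F. Knop and G. R\"ohrle, Spherical subgroups in simple algebraic groups, \emph{Compositio Math.} 151 (2015).
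\bibitem{Lu} G. Lusztig, Affine Hecke algebras and their graded version, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem{Mac1} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.
\bibitem{Mac2} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.
\bibitem{Off} O. Offen, Relative spherical functions on $p$-adic symmetric spaces (three cases), \emph{Pacific J. Math.} 215 (2004).
\bibitem{Sak} Y. Sakellaridis, Spherical functions on spherical varieties, \emph{Amer. J. Math.} 135 (2013).
\bibitem{SV} Y. Sakellaridis and A. Venkatesh, Periods and harmonic analysis on spherical varieties, \emph{Ast\'erisque} 396 (2017).
\bibitem{SVP} J. Shen and R. Van Peski, Groups with pairings, Hall modules, and Hall-Littlewood polynomials, arXiv preprint, 2025.
\bibitem{Swan} R. G. Swan, Projective modules over Laurent polynomial rings, \emph{Trans. Amer. Math. Soc.} 237 (1978).
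\bibitem{Tate} J. Tate, Fourier analysis in number fields and Hecke's zeta-functions, in \emph{Algebraic Number Theory}, Academic Press, 1967.
\bibitem{Vog} D. Vogan, The algebraic structure of the representations of semisimple Lie groups I, \emph{Ann. of Math.} 109 (1979).
\bibitem{Vust} T. Vust, Op\'eration de groupes r\'eductifs dans un type de c\^ones presque homog\`enes, \emph{Bull. Soc. Math. France} 102 (1974).
\end{thebibliography}

\end{document}
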